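\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Gc}{\mathcal G}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\dist}{dist}

\title[Whitney stratification of semicalibrated currents]{Whitney stratification of semicalibrated currents in codimension two and of pseudoholomorphic cycles}
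\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the support of an integral cycle of codimension two, semicalibrated by a smooth form, has a locally finite Whitney stratification by smooth submanifolds. The same holds for pseudoholomorphic integral cycles of any dimension and codimension in smooth almost complex manifolds. In particular, these currents are triangulable and locally conical. We also show that their second fundamental form is locally square integrable and that the graph of their Gauss map has locally finite area. By examples of Liu, the first statement fails in codimension three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the shape of a semicalibrated current near an arbitrary singular point. We begin with the terminology.

\begin{definition}
A \emph{semicalibration} on a Riemannian manifold is an $m$-form $\phi$ of comass at most one. A locally integral $m$-current $T$ is \emph{semicalibrated} by $\phi$ if $\phi(\vec T)=1$ holds $\|T\|$-almost everywhere.
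\end{definition}

Our manifolds, metrics and semicalibrations are $C^\infty$. Since we study interior points, we assume $\partial T=0$. The set $\Reg(T)$ consists of the points of $\spt T$ near which $T$ is a multiple of a smooth embedded submanifold, and $\Sing(T)=\spt T\setminus\Reg(T)$.

Much is known about the size of $\Sing(T)$. It is discrete if $m=2$ \cite{DLSS}. In general it has dimension at most $m-2$ \cite{Sp}, as in Almgren's theorem for area-minimizing currents \cite{Alm}. Minter, Parise, Skorobogatova and Spolaor \cite{MPSS} proved that it is countably $(m-2)$-rectifiable, with a unique tangent cone at $\Hc^{m-2}$-almost every point. For area-minimizing currents there are also measure bounds for part of the singular set \cite{CS}, and results on the asymptotics and local topology at branch points \cite{KW3,KW4}. These theorems do not say that the singular set is made of manifolds, or that $T$ has finite topology near every point. In general this is too much to ask: Liu \cite{Liu} constructed currents of codimension three, calibrated by smooth forms, whose singular sets have any prescribed dimension in $[0,m-2]$.

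The model for a complete answer is complex geometry. An integral cycle calibrated by a power of a K\"ahler form is an analytic variety \cite{King}, and analytic varieties have Whitney stratifications \cite{Wh}. For non-integrable almost complex structures, the corresponding description is known for curves \cite{RT,DLSS}. In higher dimensions tangent cones are unique \cite{Be1}, but to our knowledge \cite{MPSS} is the best available result on the singular set. See \cite{Ca} for a recent discussion, and \cite{Zh} for the related problem of intersecting two almost complex submanifolds.

We obtain the full stratified picture in two settings. A \emph{Whitney stratification} of a closed set is a locally finite partition into connected smooth embedded submanifolds, the strata, with two properties. First, the closure of each stratum is a union of strata. Second, Whitney's condition (b) holds for any two strata $S\neq Y$: if $x_i\in S$ and $y_i\in Y$ converge to $y\in Y$, if $T_{x_i}S\to\varpi$, and if the lines $\R(x_i-y_i)$ converge to $\ell$ in some chart, then $\ell\subset\varpi$.

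\begin{theorem}\label{t:codim2}
Let $T$ be a semicalibrated $m$-dimensional cycle in an open subset of $\R^{m+2}$, endowed with any smooth metric. Then:
\begin{itemize}
\item[(i)] $\spt T$ has a Whitney stratification with strata of dimensions $m,m-2,m-4,\dots$, each of locally finite volume. The $m$-dimensional strata are the components of $\Reg(T)$, and the density of $T$ is constant on every stratum.
\item[(ii)] The second fundamental form of $\Reg(T)$ belongs to $L^2_{\rm loc}(\|T\|)$, and the graph of the Gauss map of $\Reg(T)$ has finite area over every compact set.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:main}
Let $(M,J,g)$ be a smooth almost Hermitian manifold with fundamental form $\Omega$, and let $T$ be an integral cycle semicalibrated by $\Omega^p/p!$. Then \textup{(i)} and \textup{(ii)} hold with $m=2p$, in any codimension. The strata are almost complex submanifolds, and integration over each of them defines a cycle in $M$.
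\end{theorem}

The theory of Whitney stratified sets \cite{Ma,Go,GM} gives the following consequence.

\begin{corollary}
In both theorems, $\spt T$ is triangulable and is locally topologically trivial along each stratum. For every $x\in\spt T$ and all small $r$, the set $\spt T\cap\overline B_r(x)$ is homeomorphic to the cone over $\spt T\cap\partial B_r(x)$. The set $\Sing(T)$ is a locally finite union of smooth submanifolds and has locally finite $\Hc^{m-2}$ measure.
\end{corollary}

Geometrically, Theorem \ref{t:main} says that the topological tameness of complex varieties does not depend on integrability, although $M$ may carry no nonconstant holomorphic function even locally. Analytically, the proof uses no center manifold and no frequency function, and it does not rely on \cite{Alm,Sp,MPSS}.

The codimension in Theorem \ref{t:codim2} cannot be raised, by Liu's examples. We assume more smoothness than \cite{MPSS} does, and we make no claim about area-minimizing currents that have no smooth semicalibration.

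\subsection{Structure of the article and comparison with the integrable case}
Our guide is Teissier's theorem \cite{Te} that a complex variety satisfies the Whitney conditions along any submanifold on which its polar multiplicities are constant. Polar varieties are not available in an almost complex manifold, and we replace them by currents.

\begin{itemize}
\item These currents are closed but are not of pure type. In Section \ref{s:prelim} we introduce a cone of \emph{$\eta$-positive} currents which contains them and is stable under the operations we need.
\item In Part 1 we extend Siu's theorem \cite{Siu} on level sets of the density to this cone. For the almost complex problem see \cite{Be3,El,TWZZ}. We adapt Skoda's potential \cite{Sk}, Kiselman's attenuation of singularities \cite{Ks} and Demailly's self-intersection method \cite{De1}. Since $\eta$-positive currents have no potentials, we work throughout with closed forms, and attenuation becomes a symplectic reduction.
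\item In Part 2 we prove the $L^2$ curvature bound and deduce from Part 1 that the graph of the Gauss map is a cycle of locally finite mass.
\item In Part 3 we define the polar currents and prove the analogue of Teissier's implication by a blow-up argument. Theorem \ref{t:codim2} is then reduced to Theorem \ref{t:main} by a dual form of Bellettini's observation \cite{Be2} that semicalibrated $2$-currents are pseudoholomorphic.
\end{itemize}

\section{Preliminaries and notation}\label{s:prelim}

Until Section \ref{s:codim2}, $(M,J,g)$ has real dimension $2n$, and the dimension of a complex plane, a current or a subvariety means half of its real dimension. Hausdorff dimension $\dim_\Hc$ is always real.

A \emph{$J$-cycle} is a locally integral cycle whose tangent planes are almost everywhere complex and positively oriented. By Wirtinger's inequality these are the currents of Theorem \ref{t:main}. A \emph{subvariety} is a closed set which is locally a finite union of supports of $J$-cycles. Its dimension is the largest dimension that occurs. We regard a current of dimension $d$ and locally finite mass as a form of degree $2(n-d)$ with measure coefficients.

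Besides the constancy and compactness theorems, we use the following facts.
\begin{itemize}
\item[(F1)] A locally flat chain of real dimension $k$ with $\Hc^k$-null support vanishes \cite[4.1.20]{Fe}.
\item[(F2)] A locally normal current of real dimension $k$ whose mass measure has positive upper $k$-density almost everywhere is rectifiable, with real multiplicity \cite[Theorem 32.1]{Si}.
\item[(F3)] A $J$-cycle has locally bounded mean curvature \cite[Section 2]{MPSS}. By Allard's theorem \cite[Section 24]{Si} and elliptic regularity, there is locally an $\eps_0>0$ such that all points of its support with density less than $1+\eps_0$ are regular.
\item[(F4)] In a complex manifold, a closed positive current defined off an analytic set, with locally finite mass near that set, extends by zero to a closed current (Skoda--El Mir, \cite[Chapter III, \S2]{De2}).
\end{itemize}

\subsection{Almost positive forms}
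Consider real forms on a complex vector space. For a $2$-form $\sigma$, let $\sigma^+$ be its $(1,1)$-part and put $|v|_\sigma^2=\sigma(v,Jv)$. If $h\ge0$ is a $(1,1)$-form, we write $\tau\prec h$ when $|\tau(v,w)|\le |v|_h|w|_h$ for all $v,w$. This relation is additive, and $h\prec h$. For a $1$-form $\alpha$ let $[\alpha]=-\alpha\wedge(\alpha\circ J)$. Then $|v|_{[\alpha]}^2=\alpha(v)^2+\alpha(Jv)^2$, and $\alpha\wedge\beta\prec s[\alpha]+s^{-1}[\beta]$ for all $s>0$.

\begin{definition}
A $2$-form $\sigma$ is \emph{$\eta$-positive} if $\sigma^+\geq0$ and $\sigma-\sigma^+\prec\eta\sigma^+$. A $2k$-form is $\eta$-positive if it lies in the closed convex cone generated by products of $k$ such $2$-forms. A current of locally finite mass is $\eta$-positive if its polar is $\eta$-positive almost everywhere.
\end{definition}

Every $J$-cycle is $0$-positive. The class of $\eta$-positive currents is preserved by weak limits, by restriction to Borel sets, and by wedge products with continuous $\eta$-positive forms. The next proof uses the scaling method of Gurvits and Samorodnitsky \cite{GS}.

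\begin{lemma}\label{l:dom}
On a complex space of dimension $q$, if $\tau_i\prec h_i$ for $i=1,\dots,q$, then
\[
|\tau_1\wedge\dots\wedge\tau_q|\le C_q\,h_1\wedge\dots\wedge h_q .
\]
\end{lemma}

\begin{proof}
We may assume $h_i>0$. Rescale the pairs $(\tau_i,h_i)$ so that $(1,\dots,1)$ minimizes $(\sum t_ih_i)^q$ among positive $t_i$ with product one. With respect to $h=\sum h_i$, each $h_i$ then has trace one, and the left side is at most $Ch^q$.

By compactness, it remains to show that $h_1\wedge\dots\wedge h_q>0$ for all semipositive forms with this normalization. For each index set $I$, the form $\sum_{i\in I}h_i\le h$ has trace $|I|$, hence rank at least $|I|$. Rado's theorem on independent transversals gives linearly independent $(1,0)$-forms $a_i$ with $\sqrt{-1}\,a_i\wedge\bar a_i\le h_i$. The product is therefore positive.
\end{proof}

Expanding products, we find a dimensional constant $\eta_0>0$ with the following property. Let $\eta\le\eta_0$, let $\Phi$ be an $\eta$-positive form of degree $2(n-d)$, let $\sigma_i$ be $\eta$-positive $2$-forms, and let $\tau_i\prec h_i$. Then, omitting wedge signs,
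\begin{equation}\label{e:pos}
|\Phi\,\tau_1\cdots\tau_d|\le C\,\Phi\,h_1\cdots h_d,\qquad
\tfrac12\Phi\,\sigma_1^+\cdots\sigma_d^+\le\Phi\,\sigma_1\cdots\sigma_d\le2\Phi\,\sigma_1^+\cdots\sigma_d^+ .
\end{equation}
Indeed, these inequalities hold for the generators of the cone and pass to its closed convex hull. In particular $|\Phi|$ is comparable to $\Phi\,\omega^d$ for any fixed $\eta$-positive $\omega$ with $\omega^+>0$. With $\Xi=\sigma_2\cdots\sigma_d$ we also obtain the Cauchy--Schwarz inequalities
\begin{equation}\label{e:CS}
|\Phi\,\alpha\,\beta\,\Xi|^2\le C(\Phi\,[\alpha]\,\Xi)(\Phi\,[\beta]\,\Xi),\qquad
|\Phi\wedge\alpha|^2\le C|\Phi|\,(\Phi\,[\alpha]\,\omega^{d-1}).
\end{equation}

\begin{lemma}\label{l:alg}
Let $\eta\le\eta_0$, with $\eta_0$ small enough.
\begin{itemize}
\item[(a)] Let $\Phi$ be $\eta$-positive of degree $2q+2$ on $E\oplus E'$, where $\dim E'=q$. The $2$-form on $E$ obtained by contracting $\Phi$ with the orientation of $E'$ is $C\eta$-positive.
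\item[(b)] A nonzero simple vector dual to an $\eta$-positive form spans a positively oriented complex plane.
\item[(c)] Let $\Psi:E\to E'$ be real linear, let $h\ge0$ be a $(1,1)$-form on $E'$, and let $\omega$ be $\eta$-positive on $E$, with $\eta>0$. Suppose $|\Psi Jv-J\Psi v|_h\le b|v|_\omega$ for all $v$. Then for $N\ge N(b,\eta)$ the form $\gamma=\Psi^*h+N\omega$ is $2\eta$-positive, and $2|v|_\gamma^2\ge|\Psi v|_h^2+N|v|^2_\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $\Phi=\sigma_1\cdots\sigma_{q+1}$ with $\sigma_i^+>0$. The conclusion involves two vectors at a time, so we may also assume $\dim E=2$. Let $\sigma$ and $h$ be the contractions of $\Phi$ and of $\sigma_1^+\cdots\sigma_{q+1}^+$. Then $h$ is a positive $(1,1)$-form. Lemma \ref{l:dom} gives $|(\sigma-h)\wedge\tau|\le C\eta h^2$ for all $\tau\prec h$. Hence $\sigma-h\prec C\eta h$.

(b) By \eqref{e:pos}, $h^d$ is positive on the vector for every $(1,1)$-form $h>0$. Write its span as $E_0\oplus E_1$, with $E_0$ the largest complex subspace. The sum $E_0\oplus E_1\oplus JE_1$ is direct. If $E_1\ne0$, then $h^d$ vanishes on the span for a metric $h$ making these summands orthogonal.

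(c) Let $A$ be the complex linear part of $\Psi$. For each $\eps>0$, Cauchy--Schwarz gives $\Psi^*h-A^*h\prec\eps A^*h+C_\eps b^2\omega^+$. Take $\eps$ small compared with $\eta$, and then $N$ large.
\end{proof}

\subsection{Coordinates and the kernel}
We fix a small dimensional constant $\eta_*>0$, specified after Proposition \ref{p:reduce}. Let $\omega_0$ be the standard form on $\C^n$, and let $\omega_{FS}$ be the Fubini--Study form giving area one to lines.

\begin{assumption}\label{a:chart}
$U\subset\C^n$ is a small coordinate ball centered at a point where $J$ and $g$ are standard. The maps $L_x:(T_xM,J,g)\to\C^n$ are unitary, smooth in $x$, and close to the identity. The constant forms $\omega=\omega_0$ and $\omega_x=L_x^*\omega_0$ are $\eta_*/2$-positive for $J$ throughout $U$.
\end{assumption}

Put $F(x,y)=L_x(y-x)$, and let $\lambda_0$ be a primitive of $\omega$. On $(\C^n\times\C)\setminus\{0\}$ consider
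\[
\theta=\frac{\operatorname{Im}(\bar z\cdot dz+\bar t\,dt)}{|z|^2+|t|^2}.
\]
The form $d\theta$ is the pullback of $2\pi\omega_{FS}$. On $U\times U\times\{|t|\le1\}$, away from the set where $x=y$ and $t=0$, define
\[
\lambda=(F,t)^*\theta+N\big(\lambda_0(x)+\lambda_0(y)\big),\qquad\gamma=d\lambda .
\]
The antilinear part of $dF$ is $O(|F|)$. By Lemma \ref{l:alg}(c), $\gamma$ is $\eta_*$-positive for a large fixed $N$. Let $\rho=(|x-y|^2+|t|^2)^{1/2}$. On vectors $\xi$ tangent to $\{t=\text{const}\}$ we have
\begin{equation}\label{e:kernel}
|\lambda|\le C\rho^{-1},\qquad|\gamma|\le C\rho^{-2},\qquad
|\xi|_\gamma^2\ge c|t|^{-2}|dF(\xi)|^2\ \text{ if }|x-y|\le|t|.
\end{equation}
We write $\lambda_{x,t}$ and $\gamma_{x,t}$ for the restrictions to the variable $y$. Constants $c,C$ may depend on the currents and on a compact subset of their domain. They do not depend on the points or on the parameters $a,t,r$. A constant multiplying $\eta$ is always dimensional.

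\part{Level sets of the density}

\section{Monotonicity and main result}

In this part, $R$ and $T$ are closed $\eta$-positive currents in an open subset of $U$, with $\eta\ge\eta_*$ small. Suppose $R$ has dimension $d\ge1$, and let $f\ge0$ be smooth with compact support. By \eqref{e:pos}, \eqref{e:kernel} and Stokes' theorem,
\begin{equation}\label{e:mean}
t^{-2d}\int_{B_t(x)}f\,d\|R\|\le C\int f\,R\wedge\gamma_{x,t}^d=-C\int R\wedge df\wedge\lambda_{x,t}\wedge\gamma_{x,t}^{d-1}.
\end{equation}
Taking $f$ to be a cutoff at scale $r$ gives
\begin{equation}\label{e:ahlfors}
t^{-2d}\|R\|(B_t(x))\le Cr^{-2d}\|R\|(B_r(x))\qquad(0<t\le r).
\end{equation}
For any $d\geq0$, the quantity
\[
D_R(x,r)=(\pi r^2)^{-d}\int_{\{|F(x,\cdot)|<r\}}R\wedge\omega_x^d
\]
is comparable to the mass ratio. By Stokes' theorem, the nonnegative integral of $R\wedge\gamma_{x,0}^d$ over $\{r<|F|<r'\}$ is the increment, from $r$ to $r'$, of
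\[
\int_{\{|F|<r\}}R\wedge(2r^{-2}\omega_x+N\omega)^d=(2\pi)^dD_R(x,r)+O(r^2).
\]
Therefore
\begin{equation}\label{e:mono}
D_R(x,r)\le D_R(x,r')+Cr'^2\qquad(r\le r').
\end{equation}
The density $\Theta_R(x)=\lim_{r\downarrow0}D_R(x,r)$ thus exists and is upper semicontinuous. Set $E_c(R)=\{\Theta_R\ge c\}$.

For a $J$-cycle $A$ of dimension $d$, $\Theta_A$ is the usual density, and $\spt A=E_1(A)=\{\Theta_A>0\}$. Hence
\begin{equation}\label{e:lower}
\|A\|(B_r(x))\ge cr^{2d}\qquad\text{for }x\in\spt A,
\end{equation}
and $\spt A$ has locally finite $\Hc^{2d}$ measure.

\begin{theorem}\label{t:siu}
Let $R,T,T_1,\dots,T_l$ be closed $\eta_*$-positive currents of any dimensions.
\begin{itemize}
\item[(a)] The current $\psi(\Theta_T)R$ is closed for every bounded Borel function $\psi$.
\item[(b)] For $c_1,\dots,c_l>0$, the set $\bigcap_iE_{c_i}(T_i)$ is a subvariety.
\end{itemize}
\end{theorem}

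\section{Regularization and attenuation}

Let $T$ have dimension $d$, and let $\chi$ be a cutoff equal to one near the closure of a ball $U'$. Write $t=e^{s+i\vartheta}$ and $X=\partial_\vartheta$. On $U'\times\{0<|t|\le1\}$ define
\begin{equation}\label{e:Lambda}
\Lambda=(2\pi)^{-d}\int_y\chi(y)\,T(y)\wedge\lambda\wedge\gamma^d+N'\big(\lambda_0(x)+|t|^2d\vartheta\big),
\qquad\Sigma=d\Lambda,\qquad\nu=\Lambda(X).
\end{equation}
These are smooth and invariant under $X$. In particular $\nu=\nu(x,s)$ and $\iota_X\Sigma=-d\nu$.

\begin{lemma}\label{l:skoda}
Let $\delta>0$. If $N'$ is large, then $\Sigma$ is $C\eta$-positive, $\nu$ is bounded, and
\[
\partial_s\nu>0,\qquad\nu(x,0)>\delta,\qquad|\nabla_x\nu|\le Ce^{-s},\qquad\lim_{s\to-\infty}\nu(x,s)=\Theta_T(x).
\]
\end{lemma}

\begin{proof}
Since $T$ is closed, $\Sigma$ is the sum of three terms. The first is $(2\pi)^{-d}\int_y\chi T\wedge\gamma^{d+1}$, which is $C\eta$-positive by Lemma \ref{l:alg}(a). The second contains $d\chi$ and is smooth across $t=0$. The third is $N'(\omega+d|t|^2\wedge d\vartheta)$. For $N'$ large, the sum of the last two is $2\eta$-positive with definite $(1,1)$-part. Hence $\partial_s\nu=\Sigma(\partial_s,X)>0$. We can also arrange $\nu(x,0)>\delta$.

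Let $q=\lambda(X)=|t|^2/(|F|^2+|t|^2)$, so that $\iota_X\gamma=-dq$. By \eqref{e:kernel} and \eqref{e:ahlfors},
\[
|\nabla_x\nu|\le C+C\int\chi|t|^2\rho^{-2d-3}\,d\|T\|\le C|t|^{-1}.
\]
Contracting \eqref{e:Lambda} with $X$ and integrating by parts gives
\[
\nu=(2\pi)^{-d}(d+1)\int\chi\,q\,T\wedge\gamma_{x,t}^d+O(|t|^2).
\]
The terms containing $N\omega$ contribute $O(|t|^2\log(2/|t|))$. Regard $q$ as a function of $r=|F|$. By Stokes' theorem, the integral of $T\wedge((F,t)^*d\theta)^d$ over $\{|F|<r\}$, at fixed $x,t$, equals $(2\pi)^d(1-q(r))^dD_T(x,r)$. Thus, for a small fixed $r_0$,
\[
\nu=(d+1)\int_0^{r_0}(1-q)^dD_T(x,r)\,|q'(r)|\,dr+o(1)\longrightarrow\Theta_T(x).
\]
Monotonicity in $s$ now shows that $\nu$ is bounded.
\end{proof}

\begin{proposition}\label{p:att}
Let $\delta>0$. There are functions $u_a\ge0$ and $1$-forms $\beta_a,\alpha_a$ on $U'$, smooth in $x$ and in $a\in(0,1]$, with the following properties. We write $\sigma_a=d\beta_a$, and a dot denotes $\partial_a$.
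\begin{itemize}
\item[(i)] The $u_a$ are uniformly bounded and decrease to $(\Theta_T-\delta)_+$ as $a\downarrow0$.
\item[(ii)] $\sigma_a$ is $C\eta$-positive, and $[du_a]\le2a\,\sigma_a^+$.
\item[(iii)] $\dot\sigma_a=d\alpha_a$ and $[\alpha_a]\le Ca^{-2}\dot u_a\,\sigma_a^+$.
\item[(iv)] The $\beta_a$ are uniformly bounded on compact subsets of $\{\Theta_T<\delta\}$.
\item[(v)] If $\Theta_T(x)\ge\delta+2\kappa$ with $\kappa>0$, then $u_a\ge\kappa$ on the ball of radius $c\kappa e^{-\kappa/a}$ about $x$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $s_a(x)<0$ be the unique solution of $\nu(x,s)+as=\delta$. Put
\[
u_a=-as_a=\nu(x,s_a)-\delta,\qquad j_a(x)=(x,e^{s_a(x)}),\qquad\beta_a=j_a^*\Lambda .
\]
Property (i) follows from Lemma \ref{l:skoda}. On a compact subset of $\{\Theta_T<\delta\}$, the functions $s_a$ take values in a fixed compact interval, on which $\partial_s\nu\ge c$. This gives (iv). For (v), take $s=-\kappa/a$. For $y$ in the stated ball, the gradient bound gives $\nu(y,s)+as\ge\delta$. Hence $s_a(y)\le s$.

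Set $\Sigma_a=\Sigma+a\,ds\wedge d\vartheta$, so that $\iota_X\Sigma_a=-d(\nu+as)$. Let $\nu'=\partial_s\nu$ along $j_a$. For a vector $v$, the vector $dj_a(v)$ is $\Sigma_a$-orthogonal to $X$. There is a unique $b=b(v)$ such that $\tilde v=dj_a(v)+bX$ is also $\Sigma_a$-orthogonal to $\partial_s$. Then $\sigma_a(v,w)=\Sigma_a(\tilde v,\tilde w)$. Thus $\sigma_a$ is a positive multiple of the contraction of $\Sigma_a^2$ with $\partial_s\wedge X$, and it is $C\eta$-positive by Lemma \ref{l:alg}(a). Since $\widetilde{Jv}-J\tilde v$ lies in the span of $\partial_s$ and $X$,
\begin{equation}\label{e:schur}
|v|^2_{\sigma_a}=|\tilde v|_\Sigma^2+a\big(ds_a(v)^2+b^2\big).
\end{equation}
This proves (ii).

Cartan's formula gives $\dot\sigma_a=d\alpha_a$, where $\alpha_a(v)=\dot s_a\Sigma(\partial_s,dj_a(v))$. We compute
\[
\dot s_a=\frac{|s_a|}{\nu'+a},\qquad\dot u_a=\nu'\dot s_a,\qquad\alpha_a(v)=-|s_a|\,b .
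\]
Moreover $ab=-\Sigma(\partial_s,\tilde v)$, so $a^2b^2\le4\nu'|\tilde v|_\Sigma^2$. With \eqref{e:schur} this yields $a(a+\nu')b^2\le4\nu'|v|^2_{\sigma_a}$. Therefore $\alpha_a(v)^2\le4a^{-2}u_a\dot u_a|v|^2_{\sigma_a}$, which is (iii).
\end{proof}

\section{Reduction of the dimension}

Let $R$ have dimension $d\ge1$, and let $u_a,\sigma_a$ be associated with $T$ and $\delta$ as above.

\begin{lemma}\label{l:cap}
The measures $e_a=R\wedge[du_a]\wedge\omega^{d-1}$ tend to zero on compact sets as $a\downarrow0$. Consequently $\psi(\Theta_T)R$ is closed for every bounded Borel function $\psi$.
\end{lemma}

\begin{proof}
For a cutoff $\zeta$, let
\[
M_a=\int\zeta^2R\wedge\sigma_a\wedge\omega^{d-1},\qquad h(a)=\int_{\spt\zeta}\dot u_a\,d\|R\| .
\]
Then $h\in L^1(0,1)$ by Proposition \ref{p:att}(i). By Proposition \ref{p:att}(iii) and \eqref{e:CS},
\[
|\dot M_a|=2\Big|\int\zeta R\wedge d\zeta\wedge\alpha_a\wedge\omega^{d-1}\Big|\le Ca^{-1}\sqrt{h(a)M_a}.
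\]
Hence $\sqrt{1+M_a}\le\sqrt{1+M_{a_0}}+Ca^{-1/2}(\int_0^{a_0}h)^{1/2}$ for $a<a_0$. Letting $a$ and then $a_0$ tend to zero gives $aM_a\to0$. The first claim follows from Proposition \ref{p:att}(ii).

If $\psi$ is $C^1$, then \eqref{e:CS} shows that the boundary of $\psi(u_a)R$ tends to zero locally in mass. So $\psi((\Theta_T-\delta)_+)R$ is closed. Let $\delta\downarrow0$. Finally, the set of admissible $\psi$ is stable under bounded pointwise limits, so it contains all bounded Borel functions.
\end{proof}

\begin{lemma}\label{l:dim}
If $\Theta_T\le\delta$ holds $\|R\|$-almost everywhere, then
\[
\dim_\Hc\{\Theta_T>\delta,\ \Theta_R>0\}\le2d-2 .
\]
\end{lemma}

\begin{proof}
Fix $\kappa>0$ and $b>2d-2$. Let $Z$ be a compact subset of $E_{\delta+\kappa}(T)\cap E_\kappa(R)\cap U'$, and let $\zeta$ be a cutoff equal to one near $Z$. Apply \eqref{e:mean} with $f=\zeta u_a$ and let $t\downarrow0$. For $x\in Z$ we get
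\[
c\kappa^2\le C\int_{\spt\zeta}u_a\,d\|R\|+C\int\zeta(y)|x-y|^{1-2d}\,d\|R\wedge du_a\|(y).
\]
The first term tends to zero. Restrict $e_a$ to $\spt\zeta$. By \eqref{e:CS} and \eqref{e:ahlfors}, the measure $\zeta\|R\wedge du_a\|$ gives mass at most $Cr^de_a(B_r(x))^{1/2}$ to $B_r(x)$. If $e_a(B_r(x))\le\eps r^b$ for all $r$, a dyadic sum bounds the second term by $C_b\sqrt\eps$.

Thus, for a small fixed $\eps$ and all small $a$, every $x\in Z$ is the center of a ball with $e_a(B_r(x))>\eps r^b$. Vitali's lemma gives $\Hc^b_\infty(Z)\le C\eps^{-1}e_a(\spt\zeta)\to0$.
\end{proof}

The next lemma will be used again in Part 2.

\begin{lemma}\label{l:tube}
Let $0\le k<n$, and let $Z$ be a closed set with $\dim_\Hc Z\le2k$. Let $Q_a=dP_a$ be a family of $\eta_0$-positive currents of dimension $k$. If the masses of the $P_a$ are locally uniformly bounded off $Z$, then the masses of the $Q_a$ are locally uniformly bounded everywhere.
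\end{lemma}

\begin{proof}
Let $\mathcal B$ be the closed set of points having no neighborhood in which the masses of the $Q_a$ are bounded. Testing with $\zeta\omega^k$, for cutoffs $\zeta$, shows that $\mathcal B\subset Z$. Suppose $\mathcal B\ne\emptyset$. Let $\eps>0$ be a small dimensional constant.

\emph{Step 1: a shell avoiding $\mathcal B$.} There are points $x\in\mathcal B$, in a fixed compact set, and arbitrarily small radii $r$ such that $\mathcal B\cap B_{2r}(x)$ is covered by $\eps^{-2k-1/2}$ balls of radius $\eps r$. Otherwise each such set contains more than $\eps^{-2k-1/2}$ points that are $\eps r$-separated. Iterating at the radii $r_0(\eps/10)^j$ then produces a Cantor subset of $\mathcal B$ of dimension at least
\[
(2k+\tfrac12)\frac{\log(1/\eps)}{\log(10/\eps)}>2k,
\]
which is impossible.

Use coordinates $z=(z',z'')\in\C^k\times\C^{n-k}$ obtained from $F(x,\cdot)/r$ by a random unitary map, and choose $b\in[\frac12,1]$ at random. A given ball of the covering meets the shell
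\[
\mathcal A=\{|z'|\le\eps,\ \big||z''|-b\big|\le\eps\}
\]
with probability at most $C\eps^{2k+1}$. So some choice gives $\mathcal A\cap\mathcal B=\emptyset$. Taking $r$ small, we make $J$ as close as we wish to the standard structure $J_0$ in $C^1(\{|z|<3\})$.

\emph{Step 2: a closed positive test form.} For $i\le k$ set
\[
\varphi=\log\frac{\eps}{2n|z_i|}+|z|^2-9,\qquad
\varkappa=-d\varphi\circ\big(J_0+\chi(\varphi)(J-J_0)\big).
\]
Here $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. On $\{\varphi\ge0\}$ the form $d\varkappa$ is uniformly close to $4\omega_0$, and it equals $4\omega_0$ where $\varphi\geq2$. Let $f$ be smooth and nondecreasing, with $f=0$ on $(-\infty,0]$ and $f=1$ on $[1,\infty)$. Then
\[
\tau_i=d(f(\varphi)\varkappa)=f'(\varphi)[d\varphi]+f(\varphi)\,d\varkappa
\]
extends across $\{z_i=0\}$ to a smooth closed $\eta_0$-positive form on $\{|z|<3\}$. The product $\Psi=\tau_1\wedge\dots\wedge\tau_k$ is supported in $\{|z'|\le\eps/2\}$ and equals $(4\omega_0)^k$ near the origin. If $k=0$, then $\Psi=1$.

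\emph{Step 3: conclusion.} Since $\Hc^{2k+1}(Z)=0$, the image of $Z$ under $z\mapsto(z',|z''|)$ is Lebesgue null. We can therefore choose a form $\Psi_0=\psi(z')\,d\mathrm{vol}(z')$ of integral one, supported in $\{|z'|<\eps/2\}$, and a cutoff $\zeta=\zeta(|z''|)\geq0$ with these properties: $\zeta=1$ for $|z''|\le b-\eps$, $\zeta=0$ for $|z''|\ge b+\eps$, and $\spt(d\zeta\wedge\Psi_0)\cap Z=\emptyset$.

By the Poincar\'e lemma with compact support in $z'$, we have $\Psi=c_0\Psi_0+d\Xi$ on $\{|z'|<\eps,\,|z''|<2\}$, where $\Xi$ has compact support in each fiber, locally uniformly in $z''$. Hence
\[
\Big|\int\zeta\,Q_a\wedge\Psi\Big|\le|c_0|\Big|\int P_a\wedge d\zeta\wedge\Psi_0\Big|+\Big|\int Q_a\wedge d\zeta\wedge\Xi\Big| .
\]
The first integral on the right involves a compact set disjoint from $Z$, and the second a compact set disjoint from $\mathcal B$. Both are bounded. By \eqref{e:pos}, the left side controls the mass of $Q_a$ near $x$. This contradicts $x\in\mathcal B$.
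\end{proof}

\begin{proposition}\label{p:reduce}
Let $0\le\delta_0<c_1$ and $c_2>0$. Suppose that $\Theta_T\le\delta_0$ holds $\|R\|$-almost everywhere, and that $\Theta_R>0$ on $\spt R\cap\{\Theta_T>\delta_0\}$. Then near any point there are a closed $K\eta$-positive current $Q$ of dimension $d-1$ and a constant $c_3>0$ such that
\[
E_{c_1}(T)\cap E_{c_2}(R)\subset E_{c_3}(Q).
\]
Here $K\ge1$ is a dimensional constant.
\end{proposition}

\begin{proof}
Choose $\delta\in(\delta_0,c_1)$ and put $\kappa=(c_1-\delta)/2$. By Lemma \ref{l:dim}, applied with a threshold in $(\delta_0,\delta)$, the closed set $Z=E_\delta(T)\cap\spt R$ has Hausdorff dimension at most $2d-2$. By Proposition \ref{p:att}(iv) and Lemma \ref{l:tube}, the currents $Q_a=R\wedge\sigma_a=d(R\wedge\beta_a)$ have locally bounded mass. Let $Q$ be a weak limit as $a\downarrow0$.

Let $x\in E_{c_1}(T)\cap E_{c_2}(R)$. Fix a small $r$, and a cutoff $\zeta$ supported in $B_r(x)$ and equal to one on $B_{r/2}(x)$. Apply \eqref{e:mean} with $f=\zeta u_a$ and $t=c\kappa e^{-\kappa/a}$. By Proposition \ref{p:att}(v), the left side is bounded below independently of $x,r,a$, once $a$ is small. The term containing $u_a\,d\zeta$ tends to zero. Write $\lambda=\lambda_{x,t}$ and $\gamma=\gamma_{x,t}$. For small $a$, \eqref{e:CS} gives
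\begin{align*}
c&\le\Big(\int\zeta R\wedge[du_a]\wedge\gamma^{d-1}\Big)\Big(\int\zeta R\wedge[\lambda]\wedge\gamma^{d-1}\Big)\\
&\le Ca\log(1/t)\int\zeta\,Q_a\wedge\gamma^{d-1}\le Cr^{2-2d}\|Q_a\|(B_r(x)).
\end{align*}
In the last step we used $a\log(1/t)\le C$ and, if $d\geq 2$, the identity in \eqref{e:mean} for $Q_a$. Mass is comparable to the pairing with $\omega^{d-1}$, so this bound passes to $Q$. Letting $r\downarrow0$ proves the claim.
\end{proof}

We enlarge $K$ so that all the results above hold for $\eta\le\eta_0/K$, and we fix $\eta_*=K^{-n-1}\eta_0$.

\section{Proof of Theorem \ref{t:siu}}

Part (a) is Lemma \ref{l:cap}; it is trivial if $R$ has dimension zero. We prove (b) in two steps.

\emph{Step 1. Let $R$ be closed and $K^{n-d}\eta_*$-positive of dimension $d$, and let $c>0$. Then $E_c(R)$ is locally contained in a subvariety of dimension at most $d$.}

If $d=0$, the set is discrete. Let $d\ge1$. By Lemma \ref{l:cap}, the currents
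\[
A=\Theta_R^{-1}R\res E_{c/2}(R),\qquad R'=R\res\{\Theta_R<c/2\}
\]
are closed. The Lebesgue differentiation theorem and (F2) show that $R\res E_{c/2}(R)$ is rectifiable. Its tangent planes are complex and positively oriented by Lemma \ref{l:alg}(b). Blowing up shows that its multiplicity equals $\Theta_R$ almost everywhere. Thus $A$ is a $J$-cycle.

Off $\spt A$ we have $R=R'$, so $E_c(R)\subset\spt A\cup E_c(R')$. Also $\Theta_{R'}\le\Theta_R<c/2$ holds $\|R'\|$-almost everywhere. Proposition \ref{p:reduce}, with both currents equal to $R'$, gives $E_c(R')\subset E_{c_3}(Q)$ with $Q$ of dimension $d-1$. We conclude by induction.

\emph{Step 2. Let $Z=\bigcap_iE_{c_i}(T_i)$, and let $A$ be a $J$-cycle of dimension $d$ near $x_0$. Near $x_0$ there is a subvariety $W$ with $Z\cap\spt A\subset W\subset Z$.}

Again we use induction, the case $d=0$ being clear. By (a), the restriction of $A$ to $\{\Theta_{T_i}\in I_i\text{ for all }i\}$ is a $J$-cycle for all Borel sets $I_i$. By \eqref{e:lower}, only boundedly many disjoint restrictions of this kind can be nonzero in a small ball about $x_0$. In that ball $A$ is therefore a finite sum of $J$-cycles, on each of which every $\Theta_{T_i}$ is almost everywhere constant. We treat each summand separately and call the constants $\theta_i$.

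If $\theta_i\ge c_i$ for all $i$, then $\spt A\subset Z$, and we take $W=\spt A$. If $\theta_i<c_i$ for some $i$, apply Proposition \ref{p:reduce} to $T_i$ and $A$, and then Step 1 to the resulting current $Q$. This shows that $Z\cap\spt A$ lies in finitely many supports of $J$-cycles of dimension less than $d$. The induction hypothesis applies to each of them.

Taking $A=\cur{U}$ in Step 2 proves (b). \qed

\medskip
For a $J$-cycle $A$, the current $A^{\rm red}=\Theta_A^{-1}A$ is a $J$-cycle of multiplicity one by (a). It has the same support as $A$ and, by the constancy theorem, the same regular set. Part (a) also shows that the restriction of a $J$-cycle to the complement of a subvariety is a $J$-cycle.

\begin{corollary}\label{c:sing}
\begin{itemize}
\item[(a)] If $A$ is a $J$-cycle of dimension $d$, then $\Sing(A)$ is a subvariety of dimension less than $d$.
\item[(b)] Let $Z$ be a subvariety of dimension at most $d$. The points of $Z$ near which it is not a smooth submanifold of dimension $d$ form a subvariety of dimension less than $d$.
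\end{itemize}
\end{corollary}

\begin{proof}
By (F3), $\Sing(A)=E_{1+\eps_0}(A^{\rm red})$ locally. This is a subvariety. It is $\Hc^{2d}$-null, because the density of $A^{\rm red}$ is one almost everywhere. This proves (a).

For (b), write $Z$ locally as $\spt A\cup\bigcup_j\spt A_j$, where $A$ has dimension $d$ and the $A_j$ have smaller dimension. By the constancy theorem, the set in question is
\[
\Sing(A)\cup\bigcup_j\spt\big(A_j\res\{\Theta_A=0\}\big).\qedhere
\]
\end{proof}

\part{The Gauss map}

\section{Square integrability of the curvature}

In this part $V$ is a $J$-cycle of multiplicity one and dimension $p$, with $1\le p\le n-2$. We write $V^\circ=\Reg(V)$. Let $\G$ be the Grassmannian of complex $p$-planes in $\C^n$, and let $\omega_\G$ be the pullback of $\omega_{FS}$ by the Pl\"ucker embedding. The Gauss map is
\[
\Gc:V^\circ\to\G,\qquad\Gc(x)=L_xT_xV .
\]
Define a $(1,1)$-form $\varrho$ on $V^\circ$ by $|v|_\varrho^2=|v|_g^2+|d\Gc(v)|^2+|d\Gc(Jv)|^2$. If $\II$ is the second fundamental form of $V^\circ$ in the coordinates of $U$, then $|v|+|d\Gc(v)|$ is comparable to $|v|+|\II(v,\cdot)|$.

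\begin{proposition}\label{p:L2}
Near any point, $\int_{V^\circ}(1+|d\Gc|^2)<\infty$. Moreover there are smooth functions $0\le\psi_a\le1$, vanishing near $\Sing(V)$ and tending to one on $V^\circ$, such that
\begin{equation}\label{e:cutoff}
\int_{V^\circ}[d\psi_a]\wedge\omega^{p-1}+\int_{V^\circ}\varrho\wedge[d\psi_a]\wedge\omega^{p-2}\longrightarrow0 .
\end{equation}
The second integral is omitted when $p=1$.
\end{proposition}

\begin{proof}
Form $\Lambda$ as in \eqref{e:Lambda} with $T=V$. Let $\Lambda_t$ and $\Sigma_t$ be the restrictions of $\Lambda$ and $\Sigma$ to $U'\times\{t\}$, for $t\in(0,1]$.

\emph{Step 1: the forms $\Lambda_t|_{V^\circ}$ are uniformly bounded on compact subsets of $V^\circ$.} Let $x$ lie in such a set, and let $v\in T_xV$ be a unit vector. Only the points $y$ in a small fixed neighborhood of $x$ need attention, and there $V$ is a single smooth sheet. In the fiber integral \eqref{e:Lambda} we may lift $v$ to $(v,e)$ with any $e\in T_yV$.

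Choose $e$ so that $w=dF(v,e)$ is orthogonal to $L_xT_yV$. Then $|e|\le C$ and $|w|\le C|F|$. The plane $L_xT_yV$ is within $C|F|$ of the complex plane $L_xT_xV$, and $F$ is within $C|F|^2$ of it. So the Hermitian product of $w$ with a unit vector of $L_xT_yV$ is $O(|F|^2)$, and its Hermitian product with $F$ is $O(|F|^3)$. The formula for $\theta$ now gives
\[
|\lambda(v,e)|\le C,\qquad|\gamma((v,e),(0,e'))|\le C|e'|\quad\text{for }e'\in T_yV .
\]
The integrand is therefore at most $C\gamma_{x,t}^p|_{T_yV}+C\rho^{1-2p}$. Its integral is bounded, by \eqref{e:mean} and \eqref{e:ahlfors}.

\emph{Step 2: for $v\in T_xV^\circ$, and with $c$ independent of $x$,}
\begin{equation}\label{e:liminf}
\liminf_{t\downarrow0}|v|^2_{\Sigma_t}\ge c|v|^2_\varrho .
\end{equation}
The main term of $|v|^2_{\Sigma_t}$ is an integral over $y\in V$ of $\gamma^{p+1}$, evaluated on the complex plane $\C v\oplus T_yV$. By \eqref{e:pos} the integrand is nonnegative and comparable to
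\[
\det(\gamma^+|_{T_yV})\,\min_{e\in T_yV}|(v,e)|_\gamma^2 .
\]
For $|y-x|\le t$, \eqref{e:kernel} bounds this from below by $ct^{-2p-2}\big(\dist(v,T_yV)^2-Ct^2|v|^2\big)$. For $y\in V$ we have $\dist(v,T_yV)=|\II(y-x,v)|+o(|y-x|)$, where $y-x$ is projected to $T_xV$. Integrating over $V\cap B_t(x)$ gives
\[
\liminf_{t\downarrow0}|v|_{\Sigma_t}^2\ge c|\II(\cdot,v)|^2-C|v|^2 .
\]
We also have $|v|^2_{\Sigma_t}\ge c|v|^2$ and $|Jv|_{\Sigma_t}=|v|_{\Sigma_t}$. Since $\II$ is symmetric, \eqref{e:liminf} follows.

\emph{Step 3: conclusion.} By Corollary \ref{c:sing}, $\dim_\Hc\Sing(V)\le2p-2$. By Step 1 and Lemma \ref{l:tube}, the currents $V\wedge\Sigma_t=d(V\wedge\Lambda_t)$ have locally bounded mass. Let $Q$ be a weak limit as $t\downarrow0$. It is closed and $C\eta_*$-positive. Fatou's lemma and \eqref{e:liminf} prove the first assertion. For $p\ge2$ they also give
\[
\int_{V^\circ}\zeta\,\varrho\wedge[d\psi]\wedge\omega^{p-2}\le C\int\zeta\,Q\wedge[d\psi]\wedge\omega^{p-2}
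\]
for all smooth $\psi$ and all cutoffs $\zeta\ge0$.

Take the functions $u_a$ of Proposition \ref{p:att} for $T=V$ and $\delta=1+\eps_0/2$. They are at least $\eps_0/2$ on $\Sing(V)$, and they tend to zero on $V^\circ$. Set $\psi_a=\psi(u_a)$, where $\psi=1$ near $0$ and $\psi=0$ on $[\eps_0/4,\infty)$. Lemma \ref{l:cap}, applied to $R=V$ and to $R=Q$, proves \eqref{e:cutoff}.
\end{proof}

\section{The graph of the Gauss map}

We first define an almost complex structure on $U\times\G$ for which the graphs of Gauss maps are almost complex. Structures of this kind go back to Gauduchon \cite{Ga}.

Let $\nabla$ be the connection making $L$ parallel, and let $\mathcal T$ be its torsion. For tangent fields $u,v$ of an almost complex submanifold, let $A(u,v)$ be $\nabla_uv$ modulo the tangent space. Then $A$ is complex linear in $v$, and $A(u,v)-A(v,u)\equiv\mathcal T(u,v)$. Consequently
\[
A(Ju,v)-JA(u,v)\equiv\mathcal T(Ju,v)-J\mathcal T(u,v).
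\]
The right side is antilinear in $u$. The left side is linear in $v$, so we may replace the right side by its complex linear part in $v$. In the frame $L$ that part is a matrix $k_x(u)\in\mathfrak{gl}(n,\C)$, antilinear in $u$ and independent of the submanifold. Denote by $k^\sharp$ the vector field that a matrix $k$ induces on a space with a $GL(n,\C)$-action. We have shown that
\begin{equation}\label{e:gauss}
d\Gc(Ju)=i\,d\Gc(u)+k_x(u)^\sharp .
\end{equation}
Thus $\hat J(u,w)=(Ju,\,iw+k_x(u)^\sharp)$ is a smooth almost complex structure on $U\times\G$. The projection to $U$ is pseudoholomorphic, and the graph $\hat V^\circ$ of $\Gc$ is an almost complex submanifold. By Lemma \ref{l:alg}(c), the closed form $\hat\omega=\omega_\G+N\omega$ is $\eta$-positive and definite for any prescribed $\eta>0$, provided $U$ is small and $N$ is large.

\begin{theorem}\label{t:lift}
The current $\hat V=\cur{\hat V^\circ}$ has locally finite mass in $U\times\G$ and is a $\hat J$-cycle.
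\end{theorem}

\begin{proof}
The statement is local, so we may shrink $U$ until Proposition \ref{p:L2} holds in $U$. Let $W=V^\circ\times\G$, an almost complex submanifold of dimension $D=p+\dim\G$. Note that $\dim\G\ge2$. We shall construct a closed current whose density detects $\hat V^\circ$.

On $W\setminus\hat V^\circ$ define
\[
\Phi(x,\varpi)=[w_1\wedge w_2]\in\PP\big(\Lambda^2(\Lambda^p\C^n)\big),
\]
where $w_1,w_2$ are Pl\"ucker vectors of $\Gc(x)$ and $\varpi$. The map $([w_1],[w_2])\mapsto[w_1\wedge w_2]$ is holomorphic and equivariant. Hence \eqref{e:gauss} gives
\[
d\Phi(\hat J\xi)-i\,d\Phi(\xi)=k_x(u)^\sharp\qquad\text{for }\xi=(u,w).
\]
This is bounded by $C|u|$. By Lemma \ref{l:alg}(c), $\tau=\Phi^*\omega_{FS}+N'\hat\omega$ is $\eta$-positive for any prescribed $\eta$, after a further shrinking of $U$ and suitable choices of $N,N'$. Then $T=\cur W\wedge\tau$ is an $\eta$-positive current of dimension $D-1$. We also have
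\begin{equation}\label{e:tau}
\tau^+\le C\dist(\Gc(x),\varpi)^{-2}(\hat\omega^++\varrho).
\end{equation}
The inverse square of the distance is integrable on $\G$. By Proposition \ref{p:L2}, $T$ has finite mass.

We claim that $T$ is closed. The form $\tau$ is closed on $W\setminus\hat V^\circ$. It is locally $O(\dist(\cdot,\hat V^\circ)^{-2})$, and $\hat V^\circ$ has real codimension at least four in $W$. So $T$ is closed off $\Sing(V)\times\G$, and $d(\psi_aT)=d\psi_a\wedge T$. By \eqref{e:CS}, the square of the mass of this current is at most $C\int T\wedge[d\psi_a]\wedge\hat\omega^{D-2}$. Insert \eqref{e:tau} and integrate over $\G$. The result is bounded by a constant times the expression in \eqref{e:cutoff}, which tends to zero. This proves the claim.

Next we compute $\Theta_T$ off $\Sing(V)\times\G$. It vanishes outside $\hat V^\circ$. At a point of $\hat V^\circ$, let $\ell$ be the differential of $w_1\wedge w_2$ on the tangent space of $W$. Its kernel is the complex plane tangent to $\hat V^\circ$, and it is complex linear and injective on the tangent space of $\G$. So $\ell$ is complex linear, of rank at least two. The blow-up of $T$ is the pullback of $\omega_{FS}$ by $[\ell]$, on the tangent space of $W$. By Crofton's formula this is an average of complex hyperplanes. Hence $\Theta_T=1$ on $\hat V^\circ$.

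By Theorem \ref{t:siu}, applied in $(U\times\G,\hat J)$, the set $E_1(T)$ is locally a finite union of supports of $\hat J$-cycles. The set $\Sing(V)\times\G$ is a subvariety, so the restrictions of these cycles to its complement are again $\hat J$-cycles. Their supports cover $\hat V^\circ$, and they are concentrated on it. Those of dimension greater than $p$ vanish, and those of dimension less than $p$ have $\Hc^{2p}$-null support. The sum of the remaining ones, reduced to multiplicity one, is $\cur{\hat V^\circ}$.
\end{proof}

\part{Whitney stratification}

\section{Polar multiplicities}

We keep the notation of Part 2. For $j=0,\dots,p$, define the \emph{polar current}
\[
\Pi_j=\cur{V^\circ}\wedge(\Gc^*\omega_\G+N\omega)^j .
\]
It is the projection of $\hat V\wedge\hat\omega^j$ to $U$. By Theorem \ref{t:lift} it is closed and has locally finite mass. By \eqref{e:gauss} and Lemma \ref{l:alg}(c), it is $\eta_*$-positive of dimension $p-j$ when $N$ is large. We call
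\[
\mu_j(V,y)=\Theta_{\Pi_j}(y)
\]
the \emph{polar multiplicities} of $V$. In particular $\mu_0(V,\cdot)=\Theta_V$.

\begin{lemma}\label{l:blow}
Let $y_i\to y$ and $r_i\downarrow0$, and suppose that $\mu_j(V,y_i)=\mu_j(V,y)$ for all $i,j$. Let $\hat V_i$ be the image of $\hat V$ under $(x,\varpi)\mapsto(F(y_i,x)/r_i,\varpi)$. A subsequence converges to a cycle $\mathbf C$ in $\C^n\times\G$ with positively oriented complex tangent planes. Limits of points of $\spt\hat V_i$ lie in $\spt\mathbf C$. Moreover,
\begin{equation}\label{e:cone}
(\pi r^2)^{j-p}\int_{\{|z|<r\}}\mathbf C\wedge\omega_0^{p-j}\wedge\omega_\G^j=\mu_j(V,y)\qquad\text{for all }r>0\text{ and all }j,
\end{equation}
and $z\in\varpi$ for every $(z,\varpi)\in\spt\mathbf C$.
\end{lemma}

\begin{proof}
The mass of $\hat V_i$ over $\{|z|<r\}$ is at most
\[
C\int_{\{|F(y_i,\cdot)|<rr_i\}}\hat V\wedge(r_i^{-2}\omega+\hat\omega)^p\le C\sum_jr_i^{2j-2p}\|\Pi_j\|(B_{2rr_i}(y_i)).
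\]
This is bounded in $i$, by \eqref{e:ahlfors}. The rescaled almost complex structures converge smoothly to the product structure. The compactness theorem gives an integral limit $\mathbf C$, which is positive. The bound \eqref{e:lower} holds uniformly in $i$, and this gives the assertion about supports.

For almost every $r$, the left side of \eqref{e:cone} is the limit of $D_{\Pi_j}(y_i,rr_i)$. By \eqref{e:mono}, for fixed $r'$ and large $i$,
\[
\mu_j(V,y_i)-o(1)\le D_{\Pi_j}(y_i,rr_i)\le D_{\Pi_j}(y_i,r')+Cr'^2 .
\]
Let $i\to\infty$, and then let $r'\downarrow0$ along radii whose spheres about $y$ carry no mass. This proves \eqref{e:cone}.

Let $\Omega_0$ be the pullback of $\omega_{FS}$ by $z\mapsto[z]$. By Stokes' theorem and \eqref{e:cone}, the nonnegative measure $\mathbf C\wedge\Omega_0^{p-j}\wedge\omega_\G^j$ vanishes on $\{z\ne0\}$ for each $j$. Hence $\Omega_0+\omega_\G$ is degenerate on almost every tangent plane of $\mathbf C$ there. Its kernel at $(z,\varpi)$ is the complex line spanned by $(z,0)$. So $(z,0)$ is tangent to $\mathbf C$ almost everywhere.

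On the other hand, a tangent vector $(u,w)$ of $\hat V_i$ at $(z,\varpi)$ satisfies $\dist(u,\varpi)\le Cr_i|z||u|$, because $\hat V$ is the graph of the Gauss map. Thus the wedge product of $\hat V_i$ with each component of the smooth vector-valued form $\operatorname{pr}_{\varpi^\perp}(dz)$ tends to zero locally in mass. These components therefore vanish on almost every tangent plane of $\mathbf C$. Applying them to $(z,0)$ gives $z\in\varpi$ almost everywhere. This is a closed condition, so it holds on $\spt\mathbf C$.
\end{proof}

\begin{corollary}\label{c:int}
The polar multiplicities are integers, and they do not depend on the chart, the frame $L$ or the constant $N$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{l:blow} with $y_i=y$, and regard $\C^n$ as an affine chart of $\PP^n$. Stokes' theorem and \eqref{e:cone} give
\[
\int\mathbf C\wedge\omega_{FS}^{p-j}\wedge\omega_\G^j=\mu_j(V,y).
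\]
So $\mathbf C$ has finite mass in $\PP^n\times\G$, and by (F4) it is an integral cycle there. Both K\"ahler classes are integral, so $\mu_j(V,y)$ is an integer. A change of chart or frame changes $\mathbf C$ by a unitary map acting on both factors. This leaves \eqref{e:cone} unchanged, and \eqref{e:cone} does not involve $N$.
\end{proof}

\begin{theorem}\label{t:teissier}
Let $Y$ be a submanifold, disjoint from $V^\circ$, on which $\mu_0(V,\cdot),\dots,\mu_p(V,\cdot)$ are constant. Then the pair $(V^\circ,Y)$ satisfies Whitney's condition \textup{(b)}.
\end{theorem}

\begin{proof}
Let $x_i,y_i,y,\varpi,\ell$ be as in condition (b). Apply Lemma \ref{l:blow} with $r_i=|F(y_i,x_i)|$. Along a subsequence, the points $(F(y_i,x_i)/r_i,\Gc(x_i))\in\spt\hat V_i$ converge to $(z,L_y\varpi)$, where $z$ is a unit vector spanning $L_y\ell$. The limit lies in $\spt\mathbf C$, so $z\in L_y\varpi$. That is, $\ell\subset\varpi$.
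\end{proof}

The same proof applies to $(S,Y)$ whenever $S$ is an open subset of $V^\circ$ disjoint from $Y$, even if $Y$ meets $V^\circ$.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Replacing $M$ by $M\times\C^2$, we may assume $p\le n-2$. Assertion (ii) follows from Proposition \ref{p:L2} and Theorem \ref{t:lift} applied to $T^{\rm red}$, since the multiplicity of $T$ is locally bounded.

We record an observation. Let $Z'\subset Z$ be subvarieties with $\dim Z'<j$, such that $Z\setminus Z'$ is a smooth submanifold of dimension $j\geq1$, and let $Y$ be a component of $Z\setminus Z'$. Then $Y$ is almost complex and has locally finite volume. The boundary of $\cur Y$ is supported in the $\Hc^{2j-1}$-null set $Z'$, so $\cur Y$ is a $J$-cycle by (F1). By \eqref{e:lower}, the components $Y$ form a locally finite family.

We now construct subvarieties
\[
\spt T=Z_p\supset Z_{p-1}\supset\dots\supset Z_0\supset Z_{-1}=\emptyset,\qquad\dim Z_j\le j,
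\]
by downward induction. The strata of dimension $j$ will be the components of $Z_j\setminus Z_{j-1}$.

Suppose that $j\ge1$, and that $Z_j$ and the strata of dimension greater than $j$ have been defined. Let $Z_j'\subset Z_j$ be the subvariety given by Corollary \ref{c:sing}(b). Consider a component $Y$ of $Z_j\setminus Z_j'$, a stratum $S$ of dimension greater than $j$, and an index $l\le\dim S$. The function $\mu=\mu_l(\cur S,\cdot)$ is globally defined and integer valued, by Corollary \ref{c:int}. Locally it is the density of a closed $\eta_*$-positive current.

By Theorem \ref{t:siu}(a) and the constancy theorem, $\mu$ equals a constant $\theta$ almost everywhere on $Y$. Upper semicontinuity gives $\mu\ge\theta$ on $\overline Y$. By Theorem \ref{t:siu}(b), the set
\[
\overline Y\cap\{\mu\ge\theta+1\}
\]
is a subvariety. It is $\Hc^{2j}$-null, so its dimension is less than $j$. These sets form a locally finite family as $Y,S,l$ vary. Let $Z_{j-1}$ be their union with $Z_j'$. This completes the induction.

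By construction, the polar multiplicities of each stratum $S$ are constant on every stratum of smaller dimension. Since $S$ is open in $\Reg(\cur S)$, Theorem \ref{t:teissier} and the remark after it give condition (b). The function $\mu_0(\cur S,\cdot)$ is positive exactly on $\overline S$, and $\overline S\setminus S\subset Z_{\dim S-1}$. Hence $\overline S$ is a union of strata. The observation above shows that the strata are locally finite and define $J$-cycles.

Finally $Z_{p-1}=\Sing(T)$, so $T=\sum k_S\cur S$, where the sum runs over the strata of dimension $p$. Therefore $\Theta_T=\sum k_S\mu_0(\cur S,\cdot)$ is constant on every stratum. \qed

\medskip
The construction makes no choices. The sets $Z_j$ are thus invariant under every diffeomorphism preserving $J$, $g$ and $T$.

\section{Proof of Theorem \ref{t:codim2}}\label{s:codim2}

Let $T$ be semicalibrated by $\phi$ in the open set $O\subset\R^{m+2}$, which we may assume connected. Trivialize $TO$ by an orthonormal frame. Define a skew-symmetric endomorphism $B$ by $g(Bu,v)=({*\phi})(u,v)$. The form $*\phi$ has comass at most one, so $|B|\le1$. At almost every point of $T$, an oriented orthonormal basis $e_1,e_2$ of the normal plane satisfies $g(Be_1,e_2)=1$. Hence $Be_1=e_2$ and $Be_2=-e_1$.

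The matrix $I-B^2$ is positive definite. Set
\[
B_1=2B(I-B^2)^{-1},\qquad B_2=(I+B^2)(I-B^2)^{-1},\qquad
J=\begin{pmatrix}B_1&-B_2\\ B_2&-B_1\end{pmatrix}.
\]
The matrices $B_1$ and $B_2$ commute, $B_1$ is skew-symmetric, $B_2$ is symmetric, and $B_1^2-B_2^2=-I$. Thus $J$ is a smooth orthogonal almost complex structure on $O\times\R^{m+2}$ with the product metric. On the normal planes of $T$ we have $B_1=B$ and $B_2=0$, so $J(e_1,0)=(e_2,0)$.

It follows that the normal planes of $\tilde T=T\times\cur{\R^{m+2}}$ are positively oriented complex lines. Up to a global sign, $\tilde T$ is therefore a $J$-cycle, and Theorem \ref{t:main} applies to it.

Translations of the second factor preserve $J$, the metric and $\tilde T$. By the last remark of Section \ref{s:proof}, every stratum of $\tilde T$ has the form $S\times\R^{m+2}$. The sets $S$ are smooth submanifolds of $O$ of even codimension and locally finite volume. They form a Whitney stratification of $\spt T$, as one sees by taking sequences in the slice $O\times\{0\}$. The regular set, the density, the second fundamental form and the Gauss map of $\tilde T$ are pulled back from those of $T$. Assertions (i) and (ii) for $T$ follow from the same assertions for $\tilde T$. \qed

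\end{document}
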